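\documentclass[a4paper,10pt]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,cite}
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=0.3ex}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\rd{\mathrm{d}}
\newcommand\NN{\mathbb{N}}
\newcommand\RR{\mathbb{R}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}

\title{Eternal Solutions, Fat Tails and the Scaling Attractor \\[0.5ex]
of the Coagulation Equation with Sum Kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}
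\maketitle

\begin{abstract}
\noindent
We classify the eternal solutions and the scaling limits of Smoluchowski's coagulation equation with the
non-solvable kernel $x^\lambda+y^\lambda$, for every $\lambda\in(0,1)$. Solutions on the time interval
$(0,\infty)$ are shown to correspond bijectively to data of L\'evy--Khintchine type, which may contain dust and
need not have a finite moment of order $\lambda$. This yields the uniqueness of the fat-tailed self-similar
profiles, their exact domains of attraction, and a linearisation of the dynamics on the scaling attractor.
The proof rests on positivity and decay results for the linearised equation in a weighted $L^1$ space
whose weight is built from the solution.
\\[1ex]
\textit{Mathematics Subject Classification \textup{(}2020\textup{)}:} 45K05; 35B40, 82C21, 44A10
\\[1ex]
\textit{Keywords:} coagulation equation, eternal solution, scaling attractor, fat tails, weighted $L^1$ space
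\end{abstract}

\section{Introduction}

Consider a population of clusters, each described by its size $x>0$, in which clusters of sizes $x$ and $y$
merge at rate $K(x,y)$. If the measure $f_t$ gives the number of clusters of each size at time $t$, then its
evolution is governed by Smoluchowski's coagulation equation, whose weak form is
\begin{equation}\label{smol}
 \frac{\rd}{\rd t}\int\varphi(x)f_t(\rd x)
 =\frac12\iint K(x,y)\bigl[\varphi(x+y)-\varphi(x)-\varphi(y)\bigr]f_t(\rd x)f_t(\rd y).
\end{equation}
The first term in the bracket accounts for the cluster that is formed, and the other two for the clusters
that disappear. Measures supported on $\NN$ correspond to the discrete equation.
The following assumption is in force in all our results.

\begin{assumption}\label{ass}
The kernel is $K(x,y)=x^\lambda+y^\lambda$ with some $\lambda\in(0,1)$. \hfill$\lozenge$
\end{assumption}

\noindent
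Formally, \eqref{smol} conserves the mass $\int xf_t(\rd x)$, while the moment
$M(t)=\int x^\lambda f_t(\rd x)$ decays like $1/t$. We allow the mass to be infinite. A solution on
$(0,\infty)$ is called \emph{eternal} if $M(t)\to\infty$ as $t\to0$, and the \emph{scaling attractor}
consists of all limits of rescaled solutions along sequences of times that tend to infinity;
see Definition~\ref{defA}.

For the solvable kernels $2$, $x+y$ and $xy$ these objects are completely understood.
Menon and Pego \cite{MP04} showed that there is a one-parameter family of self-similar profiles, all but one
of which have algebraic (`fat') tails, and that their domains of attraction are characterised by regular
variation. Bertoin \cite{Ber} found a L\'evy--Khintchine representation of the eternal solutions for $x+y$.
In \cite{MP08} this representation was extended to all three kernels and used to show that the dynamics on
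the scaling attractor is conjugate to a linear rescaling and is chaotic. These works depend on explicit
solution formulae.

Much less is known for other kernels. Profiles of finite mass were constructed in \cite{FL05,EMR}.
For the sum kernel their behaviour at the origin is described in \cite{FL06a}, and Ca\~nizo and Mischler
\cite{CM} proved that such a profile is determined by its mass together with its moment of order $\lambda$.
Uniqueness of the profile of given mass holds for inverse power law kernels \cite{Lau} and near the constant
kernel \cite{NTV}, and convergence holds for small bounded perturbations of the constant kernel \cite{CT};
see \cite{LNV} for the diagonal kernel. Niethammer and Vel\'azquez \cite{NV} constructed profiles with tails
$x^{-1-\rho}$, $\rho\in(\lambda,1)$, for a class of kernels that includes ours, and Throm \cite{Thr} proved
uniqueness of fat-tailed profiles near the constant kernel. As regards the initial value problem, Fournier and
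Lauren\c{c}ot \cite{FL06b} proved well-posedness when $M(0)<\infty$, which is exactly the case that excludes
eternal solutions. Existence in the presence of dust, i.e.\ of mass located at size zero, is studied in \cite{EM}.
To our knowledge, the following questions have remained open for every non-solvable kernel that is
positive on $(0,\infty)^2$, apart from the perturbative answer to (Q1) in \cite{Thr}.
\begin{enumerate}[label=(Q\arabic*)]
\item Is a fat-tailed profile determined by its tail?
\item What are the domains of attraction of these profiles, and are there other scaling limits?
\item What are the eternal solutions, and what is the dynamics on the scaling attractor?
\end{enumerate}
We answer all three under Assumption~\ref{ass}, with no smallness condition on $\lambda$.

Our method comes from the work of Kerr and Langer \cite{KL} on the well-posedness of discrete
coagulation--fragmentation systems, which builds on \cite{KLL}. Their idea is not to fix a moment space in
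advance, but to fit the weight of an $\ell^1$ space to the coefficients, so that the gain term of a
fragmentation operator is strictly dominated by the loss term; see
\cite[Assumption~4.1 and Proposition~4.7]{KL}. Once positivity is known, the weighted norm is a linear
functional and can be estimated by Gr\"onwall's inequality. There is no fragmentation in \eqref{smol}.
However, if we linearise the Laplace transform of \eqref{smol} about an arbitrary solution, then an operator
of fragmentation type appears in the Laplace variable. We prove a positivity result for this linear equation
and construct a weight, depending on the solution, in which its positive solutions decay at a universal rate.

The main result of the paper is Theorem~\ref{main}. It states that every pair consisting of an amount of
dust $d\ge0$ and a measure $g$ with $\int\min\{x,x^\lambda\}g(\rd x)<\infty$, not both zero, is the initial
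datum of exactly one solution, that there are no other solutions on $(0,\infty)$, and that the solution map
is a homeomorphism onto its range. No regularity or scaling behaviour is required of $g$.
Questions (Q1) and (Q2) are then answered in Theorems~\ref{profiles} and \ref{domains}, and (Q3) in
Theorem~\ref{attractor}. Our concern is with general data and fat tails; the end point $\rho=1$, which
corresponds to finite mass, is included because the classification would be incomplete without it.

The paper is arranged as follows. Section~\ref{s2} introduces the space of data and contains a priori
estimates. In Section~\ref{s3} we state and prove the two results about the linearised equation.
They are applied in Section~\ref{s4}, first to a truncation of the initial datum and then to the questions above.

\section{Preliminaries}\label{s2}

We begin with some notation. A prime denotes the derivative with respect to the Laplace variable $p$, and
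$C,C_0,C_1,\ldots$ are positive constants that depend only on $\lambda$. Weak convergence of finite measures
refers to bounded continuous test functions. With $\beta:=\lambda/\Gamma(1-\lambda)\in(0,1)$ we have
\begin{equation}\label{power}
 x^\lambda=\beta\int_0^\infty(1-e^{-px})p^{-1-\lambda}\,\rd p,\qquad x>0.
\end{equation}

\subsection{Bernstein functions}

Let $\cB$ be the set of all non-zero functions of the form
\begin{equation}\label{LK}
 \Psi(p)=dp+\int_{(0,\infty)}(1-e^{-px})g(\rd x),\qquad
 d\ge0,\quad g\ge0,\quad \int\min\{x,x^\lambda\}g(\rd x)<\infty.
\end{equation}
The pair $(d,g)$ is determined by $\Psi$; when $d=0$ we call $\Psi$ the \emph{transform} of $g$. Set
\[
 m[\Psi](p):=\beta\int_0^p\Psi(z)z^{-1-\lambda}\,\rd z,\qquad M[\Psi]:=m[\Psi](\infty)\in(0,\infty].
\]
By Tonelli's theorem,
\begin{equation}\label{chi}
 m[\Psi](p)=\frac{\beta d}{1-\lambda}\,p^{1-\lambda}+\int x^\lambda\chi(px)g(\rd x),\qquad
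 \chi(y):=\beta\int_0^y\frac{1-e^{-z}}{z^{1+\lambda}}\,\rd z,
\end{equation}
where $\chi(y)$ is comparable to $\min\{1,y^{1-\lambda}\}$ and $\chi(\infty)=1$. Hence $M[\Psi]=\infty$ if
$d>0$, and $M[\Psi]=\int x^\lambda g(\rd x)$ otherwise. In particular, $\Psi(p)\le M[\Psi]p^\lambda$.

The set $\cB$ consists exactly of the non-zero Bernstein functions with $m[\Psi](1)<\infty$.
Compositions and finite pointwise limits of Bernstein functions are again Bernstein functions; see
\cite[Chapter~3]{SSV}. Each $\Psi\in\cB$ is increasing and concave, so that $\Psi(p)/p$ is non-increasing
and $p\Psi'(p)\le\Psi(p)$. Moreover, $\Psi$ is holomorphic for $\operatorname{Re}p>0$, where it satisfies
$\operatorname{Re}\Psi(p)>0$ and $|\Psi(p)|\le C\Psi(|p|)$. We equip $\cB$ with the metric
\[
 \dist(\Psi,\widetilde\Psi):=\beta\int_0^1|\Psi(p)-\widetilde\Psi(p)|\,p^{-1-\lambda}\,\rd p,
\]
and we write $\Psi_n\Rightarrow\Psi$ if $\Psi_n\to\Psi$ in $\cB$ and $M[\Psi_n]\to M[\Psi]<\infty$.

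\begin{lemma}\label{top}
Let $\Psi_n,\Psi\in\cB$ correspond to $(d_n,g_n)$ and $(d,g)$ respectively.
\begin{enumerate}
\item If $\liminf_n\Psi_n(1)>0$ and $\lim_{p\to0}\limsup_n m[\Psi_n](p)=0$, then a subsequence of
$(\Psi_n)$ converges pointwise and in $\cB$.
\item We have $\Psi_n\to\Psi$ in $\cB$ if and only if $H_n:=d_n\delta_0+\min\{x,x^\lambda\}g_n$ converges
weakly on $[0,\infty)$ to the corresponding measure $H$. In this case $\Psi_n$, $\Psi_n'$ and $m[\Psi_n]$
converge pointwise on $(0,\infty)$.
\item If $M[\Psi_n]$ and $M[\Psi]$ are finite, then $\Psi_n\Rightarrow\Psi$ if and only if
$x^\lambda g_n\to x^\lambda g$ weakly on $(0,\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Concavity gives $p^{-\lambda}\Psi_n(p)\le Cm[\Psi_n](p)$. Hence the concave functions $\Psi_n$ are
locally bounded, and a subsequence converges locally uniformly on $(0,\infty)$ to a non-zero Bernstein
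function. The second hypothesis provides uniform integrability at $0$.

(ii) By (i) and analyticity, convergence in $\cB$ implies pointwise convergence of $\Psi_n$, and hence of
$m[\Psi_n]$ and, by concavity, of $\Psi_n'$. Since $\Psi_n'$ is the Laplace transform of
$d_n\delta_0+xg_n$, we obtain $H_n\to H$ vaguely on $[0,\infty)$. By \eqref{chi}, $m[\Psi](1)=\int h\,\rd H$
with a continuous function $h$ that is bounded above and below by positive constants. The convergence is
therefore weak. Conversely, weak convergence implies the convergence of $\Psi_n(p)$ and of $m[\Psi_n](1)$,
and we can apply Scheff\'e's lemma.

(iii) This follows from (ii) and the formula for $M[\Psi]$.
\end{proof}

\noindent
By (ii), the transforms of measures supported on finitely many positive rationals are dense in $\cB$,
and $\cB$ is separable.

\subsection{Solutions and a priori estimates}

As in \cite{MP04}, we use the test functions $\varphi(x)=1-e^{-px}$, for which the bracket in \eqref{smol}
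equals $-\varphi(x)\varphi(y)$. Note that these test functions rule out an influx of mass from size zero at
positive times.

\begin{definition}\label{defsol}
Let $f_t$, $t>0$, be measures with transforms $\Phi(t)=\Phi(t,\cdot)\in\cB$, and set
\[
 \Lambda(t,p):=\int x^\lambda(1-e^{-px})f_t(\rd x).
\]
We call $(f_t)_{t>0}$, or $\Phi$, a \emph{solution} if, for every $p>0$, the function $\Lambda(\cdot,p)$ is
locally integrable and $\Phi(\cdot,p)$ is locally absolutely continuous on $(0,\infty)$, and
\begin{equation}\label{eq}
 \partial_t\Phi=-\Lambda\Phi.
\end{equation}
\end{definition}

\noindent
For a solution we write $m(t,p):=m[\Phi(t)](p)$ and $M(t):=M[\Phi(t)]$. The inequality
$y^{1+\lambda}\le\max\{y,y^2\}\le e^y-1$ shows that
$\Lambda'=\int x^{1+\lambda}e^{-px}f_t(\rd x)\le p^{-1-\lambda}\Phi$. Thus
\begin{equation}\label{basic}
 \beta\Lambda'\le m',\qquad \beta\Lambda\le m.
\end{equation}
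Since $\partial_tm(t,p)=-\int_0^p\Lambda m'\,\rd z$, it follows that
\begin{equation}\label{mdot}
 -\frac{m^2}{\beta}\le\partial_tm\le-\frac{\beta\Lambda^2}{2}.
\end{equation}
Nothing is assumed in Definition~\ref{defsol} about $t\to0$ or about the finiteness of $M(t)$. The next
lemma supplies both; for related estimates, which exclude a dust phase, see \cite{EM}.

\begin{lemma}\label{apriori}
Let $\Phi$ be a solution.
\begin{enumerate}
\item As $t\downarrow0$, $\Phi(t)$ increases to a function $\Phi(0)\in\cB$, which we call the \emph{datum}
of $\Phi$. If $t\,m(t,p)\le\beta/2$, then $m(0,p)\le2m(t,p)$.
\item For $t>0$ we have $-M^2\le\frac{\rd}{\rd t}M\le0$ and
\begin{equation}\label{Mbounds}
 \frac{1}{t+1/M(0)}\le M(t)\le\frac{C_0}{t}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{mdot}, $1/m(\tau,p)\ge1/m(t,p)-t/\beta$ for $0<\tau<t$. So $m(\tau,p)\le2m(t,p)$ whenever
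$t\,m(t,p)\le\beta/2$, and the latter holds for $t=1$ and small $p$. By monotone convergence and concavity,
the limit $\Phi(0)$ is finite everywhere and belongs to $\cB$.

(ii) Since $\min\{1,y^{1-\lambda}\}\le C\int_1^\infty(1-e^{-yz})z^{\lambda-2}\,\rd z$, relation \eqref{chi} gives
\[
 m(\tau,p)\le C\int_1^\infty\Lambda(\tau,pz)z^{\lambda-2}\,\rd z,\qquad\tau>0.
\]
We integrate over $\tau\in(t/2,t)$ and use the Cauchy--Schwarz inequality, the upper bound in \eqref{mdot}
and the relation $m(\tau,pz)\le z^{1-\lambda}m(\tau,p)$, $z\ge1$. This yields
\[
 t\,m(t,p)\le C\int_1^\infty\bigl(t\,m(\tfrac t2,pz)\bigr)^{1/2}z^{\lambda-2}\,\rd z
 \le C\bigl(\tfrac t2\,m(\tfrac t2,p)\bigr)^{1/2}.
\]
The number $Y:=\sup_{t\le T}t\,m(t,p)$, which is finite by (i), therefore satisfies $Y\le C\sqrt Y$.
As $T$ and $p$ are arbitrary, $M(t)\le C_0/t$. The remaining claims follow from
$\frac{\rd}{\rd t}M=-\int_0^\infty\Lambda m'\,\rd z$ and $0\le\Lambda\le M$.
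\end{proof}

\begin{lemma}\label{compact}
Let $\Phi_n$ be solutions whose data $\Psi_n$ converge to $\Psi$ in $\cB$. Then there exists a solution
$\Phi$ with datum $\Psi$ such that, along a subsequence, $\Phi_n(t)\to\Phi(t)$ in $\cB$ for all $t\ge0$.
Moreover, every $\Psi\in\cB$ is the datum of at least one solution.
\end{lemma}

\begin{proof}
By \eqref{basic} we have $0\le-\partial_t\log\Phi_n=\Lambda_n\le m[\Psi_n]/\beta$, and $\Phi_n\le\Psi_n$ is
concave in $p$. Hence a subsequence converges locally uniformly on $[0,\infty)\times(0,\infty)$ to a positive
function $\Phi$, and $\Phi_n(t)\to\Phi(t)$ in $\cB$ by Lemma~\ref{top}\,(i). For $t>0$, Fatou's lemma gives
$M[\Phi(t)]\le C_0/t$, so that $\Phi(t)$ is the transform of a measure. The function
$x^\lambda(1-e^{-px})/\min\{x,x^\lambda\}$ extends to a bounded continuous function on $[0,\infty)$.
Therefore $\Lambda_n\to\Lambda$ pointwise by Lemma~\ref{top}\,(ii), and we can pass to the limit in the
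integrated form of \eqref{eq}.

If $g$ is a finite measure with compact support in $(0,\infty)$, then, since $K(x,y)\le(1+x)+(1+y)$,
equation \eqref{smol} has a global mass-conserving solution that starts from $g$ and admits all bounded
measurable test functions; see \cite[Theorem~2.1]{Nor}. The last assertion now follows by density.
\end{proof}

\subsection{Data with a finite moment of order $\lambda$}\label{s23}

In this subsection let $\Psi\in\cB$ with $M[\Psi]<\infty$, and let $T>0$. We use the fractional derivative
\[
 \cD h(p):=\beta\int_0^\infty\bigl(h(p+y)-h(p)\bigr)y^{-1-\lambda}\,\rd y,\qquad\text{where } h(0):=0.
\]
Call a function $h$ on $[0,T]\times(0,\infty)$ \emph{admissible} if $h$ and $h'$ are continuous and
$|h|+p|h'|\le c\Psi$ for some $c$. In this case integration by parts gives
\begin{equation}\label{dom}
 \cD h(t,p)=\frac\beta\lambda\int_0^\infty h'(t,p+y)y^{-\lambda}\,\rd y,\qquad
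 |h'(t,p+y)|y^{-\lambda}\le c\Psi(y)y^{-1-\lambda}.
\end{equation}
By dominated convergence, $\cD h$ is continuous on $[0,T]\times[0,\infty]$ and vanishes at $p=\infty$.

Let $\Phi$ be a solution with datum $\Psi$. Then $e^{-M(0)t}\Psi\le\Phi(t)\le\Psi$, and $t\mapsto\Phi(t)$ is
continuous on $[0,\infty)$ with respect to $\Rightarrow$. Define
\[
 V:=M-\Lambda=\int x^\lambda e^{-px}f_t(\rd x),\qquad W:=M-m=\beta\int_p^\infty\Phi(t,z)z^{-1-\lambda}\,\rd z.
\]
Both functions decrease strictly from $M$ to $0$ as $p$ runs through $[0,\infty]$, and $\beta V\le W$ by
\eqref{basic}. The functions $\Phi$ and $\Phi V$ are admissible, and \eqref{power} and \eqref{eq} yield
\begin{equation}\label{Veq}
 V=\cD\Phi,\qquad M=\cD\Phi(0),\qquad \partial_tV=\cD(\Phi V)-MV.
\end{equation}
Here and below, $\cD h(0)$ is the value at $p=0$. If $u$ is continuous on $[0,\infty]$ and $\Phi u$ is
admissible, then, with $t$ suppressed,
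\begin{equation}\label{prod}
 \cD(\Phi u)(p)=V(p)u(p)+\beta\int_p^\infty\Phi(z)\frac{u(z)-u(p)}{(z-p)^{1+\lambda}}\,\rd z,
 \qquad p\in[0,\infty].
\end{equation}

Uniqueness for data with $M[\Psi]<\infty$ goes back to \cite{FL06b}. We need a stability estimate in a
different norm and in both directions of time, which we obtain by Ovsyannikov's method \cite{Ovs}.
For $\theta\in[\pi/6,\pi/3]$ set
\[
 \|G\|_\theta:=\sup\bigl\{|G(p)|/\Psi(|p|):p\ne0,\ |\arg p|\le\theta\bigr\}.
\]

\begin{lemma}\label{lip}
Let $\Phi$ and $\widetilde\Phi$ be solutions whose data are bounded above by $\Psi$. Then
\[
 \|\Phi(t)-\widetilde\Phi(t)\|_{\pi/6}\le L\,\|\Phi(t_0)-\widetilde\Phi(t_0)\|_{\pi/3}
 \qquad\text{for all } t,t_0\in[0,T],
\]
where $L$ depends only on $\lambda$ and on an upper bound for $TM[\Psi]$.
\end{lemma}

\begin{proof}
By analyticity, \eqref{eq} and the identity $V=\cD\Phi$ hold for $\operatorname{Re}p>0$, where
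$|\Lambda|\le2M[\Psi]$ and $|\Phi|,|\widetilde\Phi|\le C\Psi(|p|)$. The difference $G:=\Phi-\widetilde\Phi$
satisfies $\|G(t)\|_{\pi/3}\le C$ and
\begin{equation}\label{diff}
 \partial_tG=-\Lambda G+\widetilde\Phi\,\bigl(\cD G-\cD G(0)\bigr).
\end{equation}
Let $\pi/6\le\theta<\theta+\delta\le\pi/3$, $|\arg p|\le\theta$ and $y>0$. Cauchy's estimate on discs of radius
$|z|\sin\delta$ about the points $z\in[p,p+y]$, and the subadditivity of $\Psi$, give
\[
 |G(p+y)-G(p)|\le C\|G\|_{\theta+\delta}
 \min\Bigl\{\frac{y\,\Psi(|p|)}{\delta|p|},\ \Psi(|p|)+\Psi(y)\Bigr\}.
\]
We use the first bound for $y<\delta|p|$ and the second one otherwise. Since
$\Psi(|p|)\le M[\Psi]|p|^\lambda$, we find that
$|\cD G(p)|+|\cD G(0)|\le CM[\Psi]\delta^{-\lambda}\|G\|_{\theta+\delta}$, and hence
\[
 \|G(t)\|_\theta\le\|G(t_0)\|_{\pi/3}
 +CM[\Psi]\delta^{-\lambda}\biggl|\int_{t_0}^t\|G(\tau)\|_{\theta+\delta}\,\rd\tau\biggr|.
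\]
Fix $\gamma\in(1,1/\lambda)$ and iterate this inequality, starting from $\theta=\pi/6$, with increments
$\delta_n$ that are proportional to $n^{-\gamma}$ and have sum $\pi/6$. The remainder tends to $0$, and the
claim follows with $L=\sum_{n\ge0}(CTM[\Psi])^n(n!)^{\gamma\lambda-1}<\infty$.
\end{proof}

\noindent
Thus a datum $\Psi$ with $M[\Psi]<\infty$ has exactly one solution, which we denote by $S(t)\Psi$.

\section{Positivity and Decay Results for the Linearised \\ Equation}\label{s3}

Throughout this section $\Phi$ is a solution with $M(0)<\infty$, and $T>0$. By \eqref{diff}, an infinitesimal
perturbation $v$ of $\log\Phi$ is expected to satisfy
\begin{equation}\label{lin}
 \partial_tv=\cD(\Phi v)-\ell(t),\qquad\text{where}\quad
 \ell(t):=\cD(\Phi v)(t,0)=\int_0^\infty m'v\,\rd p
\end{equation}
is the corresponding perturbation of $M(t)$.

\begin{definition}\label{deflin}
A function $v$ is a \emph{solution of} \eqref{lin} on $[0,T]$ if $\Phi v$ is admissible, \eqref{lin} holds on
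$[0,T]\times(0,\infty)$, and $v(0,\cdot)$ extends continuously to $[0,\infty]$ with $v(0,0)=0$.
\end{definition}

\noindent
It follows from \eqref{dom} that $v$ and $\partial_tv$ are then continuous on $[0,T]\times[0,\infty]$, that
\eqref{lin} holds on this set, and that $v(t,0)=0$.

\subsection{General positivity and decay results}

We first state the two theorems of this section; their proofs occupy Sections~\ref{s32} and \ref{s33}.
The term $-\ell(t)$ in \eqref{lin} has the wrong sign for an ordinary maximum principle, and so we work with a
smaller cone than that of non-negative functions. We say that $v(t,\cdot)$ is \emph{$\Lambda$-convex} if it is
a convex function of the variable $\Lambda(t,\cdot)\in[0,M(t)]$.

\begin{theorem}\label{pos}
Let $v$ be a solution of \eqref{lin} such that $v(0,\cdot)$ is non-negative and $\Lambda$-convex. Then
$v(t,\cdot)$ is non-negative and $\Lambda$-convex for every $t\in[0,T]$. In particular, $v'\ge0$.
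\end{theorem}

\begin{theorem}\label{decay}
There exist $\kappa>0$ and $C_1>0$, depending only on $\lambda$, such that every solution $v$ of \eqref{lin}
with $v'\ge0$ satisfies
\begin{equation}\label{decayeq}
 0\le\frac{\ell(t)}{M(t)^{1+\kappa}}\le C_1\frac{\ell(0)}{M(0)^{1+\kappa}},\qquad t\in[0,T].
\end{equation}
\end{theorem}

\begin{remark}
For $0\le p<y$ set
\[
 A(p,y):=\beta\int_y^\infty\Phi(z)(z-p)^{-1-\lambda}\,\rd z,\qquad\text{so that}\quad A(0,y)=W(y).
\]
If $v'\ge0$, then, by \eqref{prod} and Tonelli's theorem, \eqref{lin} reads
\begin{equation}\label{frag}
 \partial_tv(p)=\int_p^\infty A(p,y)v'(y)\,\rd y+V(p)\int_0^pv'(y)\,\rd y-\int_0^\infty W(y)v'(y)\,\rd y.
\end{equation}
In the equation for the density $v'$, the first term describes jumps from $y$ to smaller values $p$ at rate
$\partial_pA(p,y)\ge0$, together with removal at rate $W(y)$. This is the operator of fragmentation type
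mentioned in the Introduction. \hfill$\lozenge$
\end{remark}

\subsection{Proof of Theorem~\ref{pos}}\label{s32}

We use a three-point maximum principle, in the spirit of Korevaar's concavity principle \cite{Kor}.
Fix $k>M(0)$.

\emph{Convexity.} For $0\le p_1\le p_2\le p_3\le\infty$ with $p_1<p_3$, define $\alpha\in[0,1]$, which depends
on $t$, by $V(p_2)=\alpha V(p_1)+(1-\alpha)V(p_3)$, and set
\[
 \Delta v:=v(p_2)-\alpha v(p_1)-(1-\alpha)v(p_3).
\]
Put $\Delta v:=0$ if $p_1=p_3$. As $|\Delta v|$ is at most the oscillation of $v$ on $[p_1,p_3]$, this is a
continuous function of $(t,p_1,p_2,p_3)$ on a compact set. We have to show that $\Delta v\le0$.

Suppose that $e^{-kt}\Delta v$ has a positive maximum. At a maximum point we have $t>0$,
$p_1<p_2<p_3$ and $\partial_t\Delta v\ge k\mu$, where $\mu:=\Delta v>0$. Choose constants $a,b$ such that
$u:=v-a-bV$ vanishes at $(t,p_1)$ and $(t,p_3)$. Since $\Delta$ annihilates $1$ and $V$, we have
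$\Delta u=\Delta v$ identically, and so $u(t,p_2)=\mu$. By varying one of the three points at a time we deduce
from maximality that, at time $t$,
\begin{equation}\label{touch}
 u\le\mu\quad\text{on } [p_1,p_3],\qquad u\ge0\quad\text{on } [0,\infty].
\end{equation}
By \eqref{Veq} and \eqref{lin}, $\partial_tu=\cD(\Phi u)+(a+bM)V-\ell$. In $\partial_t\Delta u$, the derivative
of $\alpha$ is multiplied by $u(p_3)-u(p_1)=0$. Hence $\partial_t\Delta v=\Delta\cD(\Phi u)$ at the maximum point.
For $p\le p_3$ let
\[
 I(p):=\beta\int_{p_3}^\infty\Phi(z)u(z)(z-p)^{-1-\lambda}\,\rd z,
\]
with $I:=0$ if $p_3=\infty$. From \eqref{prod} and \eqref{touch} we obtain
\[
 \cD(\Phi u)(p_1)\ge I(p_1),\qquad \cD(\Phi u)(p_2)\le\mu V(p_2)+I(p_2),\qquad \cD(\Phi u)(p_3)=I(p_3).
\]
Now $I$ is non-decreasing and convex in $p$, and $p$ is a convex function of $\Lambda$ because $\Lambda$ is
increasing and concave in $p$. Hence $\Delta I\le0$. It follows that
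$k\mu\le\partial_t\Delta v\le\mu V(p_2)\le\mu M(0)$, which is a contradiction.

\emph{Non-negativity.} Suppose that $e^{-kt}v$ has a negative minimum at $(t,p)$, and write $v(t,p)=-\mu$.
Then $t>0$, $p\in(0,\infty]$ and $\partial_tv(t,p)\le-k\mu$. The function $u:=v(t,\cdot)+\mu$ is non-negative,
with $u(0)=\mu$ and $u(p)=0$. By $\Lambda$-convexity, $u\le\mu$ on $[0,p]$. Since
$(z-p)^{-1-\lambda}\ge z^{-1-\lambda}$ for $z>p$, we obtain
\[
 \partial_tv(t,p)=\mu\Lambda(p)+\cD(\Phi u)(p)-\cD(\Phi u)(0)\ge-\int_0^pm'u\,\rd z\ge-\mu M(0),
\]
which is again a contradiction. Finally, a non-negative convex function on $[0,M(t)]$ that vanishes at $0$ is
non-decreasing. \qed

\subsection{Proof of Theorem~\ref{decay}}\label{s33}

The weight will be a function of $q:=W/M\in[0,1]$. We need two lemmas. The first one shows that $q$
decreases in time.

\begin{lemma}\label{qlem}
We have $\partial_tq\le-\frac\beta4Mq(1-q)$.
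\end{lemma}

\begin{proof}
Let $p\in(0,\infty)$. Since $\partial_tW=-\int_p^\infty\Lambda m'\,\rd z$,
$\partial_tm=-\int_0^p\Lambda m'\,\rd z$ and $q/(1-q)=W/m$, it follows from \eqref{basic} that
\begin{align*}
 -\partial_t\log\frac{q}{1-q}
 &=\frac1W\int_p^\infty\bigl(\Lambda(z)-\Lambda(p)\bigr)m'(z)\,\rd z
 +\frac1m\int_0^p\bigl(\Lambda(p)-\Lambda(z)\bigr)m'(z)\,\rd z\\
 &\ge\frac\beta M\int_0^\infty|\Lambda(z)-\Lambda(p)|\,\Lambda'(z)\,\rd z
 =\frac{\beta}{2M}\bigl(\Lambda(p)^2+V(p)^2\bigr)\ge\frac{\beta M}{4}. \qedhere
\end{align*}
\end{proof}

The second lemma takes the place of the weight condition in \cite[Assumption~4.1]{KL}. The removal rate
$W=qM$ degenerates where $q$ is small, and there Lemma~\ref{qlem} provides decay instead. Where $q$ is not
small we make the weight almost constant, so that the jumps cost little.

\begin{lemma}\label{weight}
There exist $\varepsilon\in(0,1)$ and $\kappa>0$, depending only on $\lambda$, such that the weight
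$w:=q/(q+\varepsilon)$ satisfies, for all $t\ge0$ and $y>0$,
\begin{equation}\label{W}
\begin{split}
 \partial_tw(y)-W(y)w(y)+\int_0^y|w'(p)|\bigl(A(p,y)-W(y)\bigr)\rd p\qquad&\\
 {}+\int_y^\infty|w'(p)|V(p)\,\rd p&\le-\kappa Mw(y).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Let $F(\xi):=\xi/(\xi+\varepsilon)$, so that $|w'|=F'(q)m'/M$. In the rest of the proof $q$ and $w$ are
evaluated at $y$. With $r:=1+q/\varepsilon$ we have $qF'(q)=w/r$ and $q/r\le\varepsilon$.
Lemma~\ref{qlem} and the relation $W(y)=M\varepsilon(r-1)$ give
\begin{equation}\label{w1}
 \partial_tw-W(y)w\le Mw\Bigl(-\frac{\beta}{4r}-\varepsilon r+2\varepsilon\Bigr).
\end{equation}

Next let $0<p<y$. Integrating by parts and using $z-p\ge(1-p/y)z$ for $z\ge y$, we obtain
\[
 A(p,y)=\frac\beta\lambda\biggl[\frac{\Phi(y)}{(y-p)^\lambda}
 +\int_y^\infty\frac{\Phi'(z)}{(z-p)^\lambda}\,\rd z\biggr]\le\Bigl(1-\frac py\Bigr)^{-\lambda}W(y).
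\]
Since $\Phi$ is increasing, $m'(p)\le\beta\Phi(y)p^{-1-\lambda}\le\lambda W(y)y^\lambda p^{-1-\lambda}$.
Together with the concavity of $F$, this shows that
$|w'(p)|\le\lambda qF'(q)y^\lambda p^{-1-\lambda}$. Therefore
\begin{equation}\label{w2}
 \int_0^y|w'(p)|\bigl(A(p,y)-W(y)\bigr)\rd p
 \le\lambda Mq^2F'(q)\int_0^1\frac{(1-z)^{-\lambda}-1}{z^{1+\lambda}}\,\rd z\le C\varepsilon Mw,
\end{equation}
where the last integral converges at both ends because $\lambda<1$. Finally, $\beta V\le W$ implies
\begin{equation}\label{w3}
 \int_y^\infty|w'|V\,\rd p\le\frac M\beta\int_0^q\xi F'(\xi)\,\rd\xi
 =\frac M\beta\int_0^q\frac{\varepsilon F(\xi)}{\xi+\varepsilon}\,\rd\xi\le\frac\varepsilon\beta Mw\log r.
\end{equation}
We add \eqref{w1}--\eqref{w3} and use $\beta^{-1}\log r\le r/2+C$. The left-hand side of \eqref{W}, divided
by $Mw$, is then at most
\[
 -\frac{\beta}{4r}-\frac{\varepsilon r}{2}+C\varepsilon\le-\sqrt{\beta\varepsilon/2}+C\varepsilon=:-\kappa,
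\]
and $\kappa>0$ if $\varepsilon$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{decay}]
Since $v'\ge0$, $v(t,0)=0$ and $w(t,\infty)=0$, the norm of $v'$ in $L^1(w\,\rd p)$ equals
\[
 N(t):=\int_0^\infty wv'\,\rd p=\int_0^\infty|w'|v\,\rd p.
\]
On $[0,T]$ the functions $v$ and $\partial_tv$ are bounded, and $w'$ and $\partial_tw'$ are dominated by a
multiple of the integrable function $m'(0,\cdot)$. We may thus differentiate under the second integral
and integrate by parts, which gives
\[
 \frac{\rd N}{\rd t}=\int_0^\infty(\partial_tw)v'\,\rd p+\int_0^\infty|w'|\,\partial_tv\,\rd p.
\]
Now insert \eqref{frag}, apply Tonelli's theorem to each of the three terms, and write
$\int_0^\infty|w'|\,\rd p=w(y)+\int_0^y|w'|\,\rd p$. The result is the integral of $v'(y)$ against the
left-hand side of \eqref{W}. Hence $\frac{\rd}{\rd t}N\le-\kappa MN$. As $\frac{\rd}{\rd t}M\ge-M^2$, the
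function $N/M^\kappa$ is non-increasing. Since $q/2\le w\le q/\varepsilon$ and
$\int_0^\infty qv'\,\rd p=\ell/M$, we arrive at \eqref{decayeq} with $C_1=2/\varepsilon$.
\end{proof}

\section{The Coagulation Equation with General Data}\label{s4}

We now return to the non-linear equation. The point of Theorem~\ref{decay} is that its constants do not
depend on the solution. It therefore survives the passage to data with $M[\Psi]=\infty$.

\subsection{Truncation of the Datum}

For $\Psi\in\cB$ and $\eta>0$ define
\[
 \Psi^\eta:=\frac{\Psi}{1+\eta\Psi}.
\]
This is the result of coagulation with the constant kernel $2$ for a time $\eta$; see \cite{MP04}.
It is a composition of Bernstein functions and satisfies $\Psi^\eta\le\min\{\Psi,1/\eta\}$. Hence
$\Psi^\eta\in\cB$ and $M[\Psi^\eta]<\infty$, so that $S(t)\Psi^\eta$ is defined. Moreover,
$\Psi^\eta\uparrow\Psi$ as $\eta\downarrow0$.

\begin{proposition}\label{trunc}
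Let $\Phi$ be any solution, and let $\Psi$ be its datum. Then, for all $\eta,t>0$,
\begin{equation}\label{key}
 S(t)\Psi^\eta\le\Phi(t)\qquad\text{and}\qquad
 0\le M[S(t)\Psi^\eta]^{-\kappa}-M[\Phi(t)]^{-\kappa}\le C_1M[\Psi^\eta]^{-\kappa}.
\end{equation}
\end{proposition}

\begin{proof}
Set $\Phi^\eta(t):=S(t)\Psi^\eta$ and $M^\eta(t):=M[\Phi^\eta(t)]$, and fix $T>0$.

\emph{Step 1: the derivative with respect to $\eta$.} For $h>0$ let $G_h:=(\Phi^\eta-\Phi^{\eta+h})/h$. Then
$G_h(0,\cdot)=\Psi^\eta\Psi^{\eta+h}$, and $|\Psi^{\eta+h}|\le1/\eta$ for $\operatorname{Re}p>0$ because
$\operatorname{Re}\Psi>0$ there. Lemma~\ref{lip}, with $\Psi^\eta$ in place of $\Psi$, gives
\[
 |G_h(t,p)|\le c\,\Psi^\eta(|p|),\qquad t\in[0,T],\quad|\arg p|\le\pi/6,
\]
where $c$ is independent of $h$ and locally bounded in $\eta$. In particular, $\Phi^\eta(t,p)$ and $M^\eta(t)$
are locally Lipschitz in $\eta\in(0,\infty)$.

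Fix $\eta$. By Cauchy's estimates, \eqref{diff} and \eqref{dom}, the functions $pG_h'$, $p^2G_h''$ and
$\partial_tG_h$ are bounded by a multiple of $\Psi^\eta$ on $[0,T]\times(0,\infty)$, uniformly in $h$.
Along a sequence $h\to0$ we therefore have $G_h\to G$ and $G_h'\to G'$ locally uniformly on this set, with an
admissible function $G$. By \eqref{dom} we can pass to the limit in the integrated form of \eqref{diff}.
Thus $v:=G/\Phi^\eta$ is a solution of \eqref{lin}, linearised about $\Phi^\eta$, with
$v(0,\cdot)=\Psi^\eta$.

\emph{Step 2: application of Section~\ref{s3}.} Let $\Psi^\eta$ be the transform of $g^\eta$. At $t=0$ the
quotient $\Lambda'/v'$ is the mean of $x^\lambda$ with respect to the probability measure proportional to
$xe^{-px}g^\eta(\rd x)$. Its derivative with respect to $p$ is $-\operatorname{Cov}(x,x^\lambda)\le0$.
Hence $v(0,\cdot)$ is $\Lambda$-convex, and Theorems~\ref{pos} and \ref{decay} apply. Wherever the derivatives
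exist, $\partial_\eta\Phi^\eta(t,p)=-G(t,p)\le0$ and $\partial_\eta M^\eta(t)=-\ell(t)$. So
\eqref{decayeq} says that, for fixed $t$ and almost every $\eta$,
\[
 0\le\partial_\eta\bigl(M^\eta(t)^{-\kappa}\bigr)\le C_1\,\partial_\eta\bigl(M^\eta(0)^{-\kappa}\bigr).
\]
Integration yields, for $0<\zeta<\eta$,
\begin{equation}\label{key2}
 \Phi^\eta(t)\le\Phi^\zeta(t),\qquad 0\le M^\eta(t)^{-\kappa}-M^\zeta(t)^{-\kappa}\le C_1M[\Psi^\eta]^{-\kappa}.
\end{equation}

\emph{Step 3: passage to the limit.} If $M[\Psi]<\infty$, then $\Phi^\zeta(t)\uparrow\Phi(t)$ as
$\zeta\downarrow0$ by Lemmas~\ref{compact} and \ref{lip}, and \eqref{key} follows from \eqref{key2} by
monotone convergence.

In the general case let $\tau>0$. The solution $\Phi(\tau+\cdot)$ has the datum $\Psi_\tau:=\Phi(\tau)$, and
$M[\Psi_\tau]<\infty$ by \eqref{Mbounds}. So \eqref{key} holds with $\Psi_\tau$ and $\Phi(\tau+t)$ in place of
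$\Psi$ and $\Phi(t)$. Keep $\eta$ fixed and let $\tau\downarrow0$. Then $\Psi_\tau^\eta\uparrow\Psi^\eta$ and
$\Phi(\tau+t)\uparrow\Phi(t)$. Since $M[\Psi^\eta]<\infty$, Lemmas~\ref{compact} and \ref{lip} show that
$S(t)\Psi_\tau^\eta\to S(t)\Psi^\eta$, and these functions are dominated by $\Psi^\eta$. Hence all terms in
\eqref{key} converge, which finishes the proof.
\end{proof}

\subsection{Existence, Uniqueness and Representation of Solutions}

Let $\cB_\infty:=\{\Psi\in\cB:M[\Psi]=\infty\}$. In terms of \eqref{LK}, $\Psi\in\cB_\infty$ means that $d>0$
or $\int_{(0,1)}x^\lambda g(\rd x)=\infty$. We can now prove our main result.

\begin{theorem}\label{main}
Let Assumption~\ref{ass} hold.
\begin{enumerate}
\item Every solution has a datum in $\cB$, and every $\Psi\in\cB$ is the datum of exactly one solution, which
we denote by $S(t)\Psi$. This solution is eternal if and only if $\Psi\in\cB_\infty$.
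\item For every $t>0$ the mapping $S(t)$ is a homeomorphism from $\cB$ onto a closed subset of $\cB$.
\item If $\Psi_n\to\Psi$ in $\cB$ and $\Psi\in\cB_\infty$, then $S(t)\Psi_n\Rightarrow S(t)\Psi$ for every $t>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) In view of Lemmas~\ref{apriori}, \ref{compact} and \ref{lip}, only uniqueness for $\Psi\in\cB_\infty$
remains to be shown. Let $\Phi$ be a solution with this datum, and let $t>0$. As $\eta\downarrow0$ we have
$M[\Psi^\eta]\to\infty$, and so \eqref{key} gives
\[
 \beta\int_0^\infty\bigl|\Phi(t)-S(t)\Psi^\eta\bigr|\,p^{-1-\lambda}\,\rd p=M[\Phi(t)]-M[S(t)\Psi^\eta]\to0.
\]
Thus $\Phi(t)=\lim_{\eta\downarrow0}S(t)\Psi^\eta$ is determined by $\Psi$.

(ii) Continuity follows from (i) and Lemma~\ref{compact}. Suppose that two solutions $\Phi$ and
$\widetilde\Phi$ agree at time $t$, and let $\tau\in(0,t)$. Lemma~\ref{lip}, applied to $\Phi(\tau+\cdot)$ and
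$\widetilde\Phi(\tau+\cdot)$ with the upper bound $\Phi(\tau)+\widetilde\Phi(\tau)$, shows that they agree at
time $\tau$. Hence their data coincide, and $S(t)$ is injective.

Now assume that $S(t)\Psi_n\to U$ in $\cB$. Then $\Psi_n\ge S(t)\Psi_n$, and Lemma~\ref{apriori}\,(i) gives
$\limsup_nm[\Psi_n](p)\le2m[U](p)$ for small $p$. By Lemma~\ref{top}\,(i), the sequence $(\Psi_n)$ is
relatively compact. Each of its limit points $\Psi$ satisfies $S(t)\Psi=U$. Thus $U$ is in the range of $S(t)$
and $\Psi_n\to S(t)^{-1}U$.

(iii) For fixed $\eta$ we have $\Psi_n^\eta\to\Psi^\eta$ and $S(t)\Psi_n^\eta\to S(t)\Psi^\eta$ in $\cB$. All
these functions are bounded by $1/\eta$, so both limits hold in the sense of $\Rightarrow$. We apply
\eqref{key} to $\Psi_n$ and to $\Psi$ and obtain
\[
 \limsup_{n\to\infty}\bigl|M[S(t)\Psi_n]^{-\kappa}-M[S(t)\Psi]^{-\kappa}\bigr|\le C_1M[\Psi^\eta]^{-\kappa}.
\]
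The right-hand side tends to $0$ as $\eta\downarrow0$.
\end{proof}

\subsection{Self-Similar Solutions and their Domains of Attraction}

For $T,s>0$ define the rescaling
\[
 (R_{T,s}\Psi)(p):=Ts^\lambda\Psi(p/s).
\]
On the level of measures it divides sizes by $s$ and multiplies numbers by $Ts^\lambda$. We have
$m[R_{T,s}\Psi](p)=Tm[\Psi](p/s)$, and $\Lambda$ is transformed in the same way. Hence
$t\mapsto R_{T,s}\Phi(Tt)$ is a solution whenever $\Phi$ is, and Theorem~\ref{main}\,(i) implies that
\begin{equation}\label{conj}
 R_{T,s}S(Tt)=S(t)R_{T,s}.
\end{equation}
A solution is \emph{self-similar} if there is a $b\in\RR$ such that $R_{t,t^b}\Phi(t)=\Phi(1)$ for all $t>0$.
The measure $f_1$ is then called its \emph{profile}. For $\rho\in(\lambda,1]$ the function $p^\rho$ belongs to
$\cB_\infty$. We set $U_\rho:=S(1)p^\rho$ and denote by $g_\rho$ the measure with transform $U_\rho$.
The existence of profiles is due to \cite{FL05,EMR,NV}; the following theorem answers (Q1).

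\begin{theorem}\label{profiles}
The self-similar solutions are exactly $S(t)(cp^\rho)$ with $c>0$ and $\rho\in(\lambda,1]$, and then
$b=1/(\rho-\lambda)$. The profile $f_1$ satisfies
\[
 \int_{(0,x]}y\,f_1(\rd y)\sim\frac{c\rho}{\Gamma(2-\rho)}\,x^{1-\rho}\qquad\text{as } x\to\infty.
\]
In particular, a profile is uniquely determined by this asymptotic behaviour.
\end{theorem}

\begin{proof}
By \eqref{conj} and the injectivity of $S(1)$, the solution with datum $\Psi$ is self-similar if and only if
$t^{1+b\lambda}\Psi(p/t^b)=\Psi(p)$ for all $t,p>0$. This means that $b\ne0$ and $\Psi=cp^\rho$ with
$\rho=\lambda+1/b$. Such a function is in $\cB$ if and only if $c>0$ and $\rho\in(\lambda,1]$.
By \eqref{eq} and \eqref{basic}, $0\le\log(\Psi(p)/\Phi(1,p))\le m[\Psi](p)/\beta$, so that
$\Phi(1,p)\sim cp^\rho$ as $p\to0$. The asymptotic formula now follows from the monotone density theorem and
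Karamata's Tauberian theorem; see \cite[Section~1.7]{BGT}.
\end{proof}

We turn to (Q2). For a solution $(f_t)_{t>0}$, let $\nu_t^s$ be the image of the probability measure
$x^\lambda f_t/M(t)$ under $x\mapsto x/s$. This is the normalisation used for the solvable kernels in \cite{MP08}.

\begin{theorem}\label{domains}
Let $\Phi$ be the solution with datum $\Psi$ as in \eqref{LK}. The following statements are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is a function $s(t)>0$ such that $\nu_t^{s(t)}$ converges weakly, as $t\to\infty$, to a
probability measure on $(0,\infty)$.
\item The function $x\mapsto d+\int_{(0,x]}y\,g(\rd y)$ is regularly varying at infinity with index $1-\rho$
for some $\rho\in(\lambda,1]$.
\end{enumerate}
If \textup{(b)} holds and $s(t)$ is defined for large $t$ by $t\,m[\Psi](1/s(t))=\beta/(\rho-\lambda)$, then
\begin{equation}\label{conv}
 R_{t,s(t)}\Phi(t)\Rightarrow U_\rho\qquad\text{as } t\to\infty.
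\end{equation}
Every limit in \textup{(a)} is then a dilation of $x^\lambda g_\rho/M[U_\rho]$.
\end{theorem}

\begin{proof}
By \cite[Section~1.7]{BGT} again, (b) holds if and only if $\Psi$ is regularly varying at $0$ with index
$\rho\in(\lambda,1]$.

Assume (b). Karamata's theorem gives $m[\Psi](r)\sim\frac{\beta}{\rho-\lambda}r^{-\lambda}\Psi(r)$ as
$r\to0$. Hence $R_{t,s(t)}\Psi\to p^\rho$ pointwise. The convergence takes place in $\cB$ by Scheff\'e's lemma,
because $m[R_{t,s(t)}\Psi](1)=m[p^\rho](1)$. Now \eqref{conj} and Theorem~\ref{main}\,(iii) yield \eqref{conv},
and (a) follows from Lemma~\ref{top}\,(iii).

Assume (a). Then $Z_t:=R_{1/M(t),s(t)}\Phi(t)\Rightarrow Z$ for some $Z\in\cB$ with $M[Z]=1$.
Define $\hat s(t)$ by $m(t,1/\hat s(t))=M(t)/2$. This function is continuous. It tends to $\infty$, since
Lemma~\ref{qlem} (applied from time $1$ onwards) and \eqref{Mbounds} show that $q(t,p)\to0$ for each $p>0$.
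The functions $m[Z_t]$ converge pointwise to the strictly increasing function $m[Z]$, and they take the value
$1/2$ at $s(t)/\hat s(t)$. Hence $s(t)/\hat s(t)$ has a limit in $(0,\infty)$. This shows that all limits in (a)
are dilations of each other, and that we may assume that $s=\hat s$.

Fix $p>0$ so small that $C_0m[Z](p)<\beta/2$, and put $r=r(t):=p/s(t)$. For large $t$ we have
$t\,m(t,r)\le C_0m[Z_t](p)\le\beta/2$, and therefore
\begin{equation}\label{back}
 m[\Psi](r)\le2m(t,r)
\end{equation}
by Lemma~\ref{apriori}\,(i). The function $B:=\log(\Psi/\Phi(t))=\int_0^t\Lambda(\tau,\cdot)\,\rd\tau$ is
non-negative, increasing and concave. With $\sigma(r):=r\Psi'(r)/\Psi(r)$, it follows from \eqref{basic} and
\eqref{back} that
\[
 0\le\sigma(r)-\frac{pZ_t'(p)}{Z_t(p)}=rB'(r)\le B(r)\le\frac t\beta\,m[\Psi](r)\le\frac{2C_0}{\beta}\,m[Z_t](p).
\]
As $t\to\infty$, the point $r(t)$ runs through all small positive numbers, and $pZ_t'(p)/Z_t(p)$ converges.
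Hence the upper and lower limits of $\sigma$ at $0$ differ by at most $2C_0m[Z](p)/\beta$. Since $p$ can be
taken arbitrarily small, $\sigma$ has a limit $\rho\in[0,1]$, and $\Psi$ is regularly varying at $0$ with index
$\rho$. Finally, by \eqref{back} and $\Psi\ge\Phi(t)$,
\[
 \beta\int_0^1\frac{\Psi(rz)}{\Psi(r)}\,z^{-1-\lambda}\,\rd z=\frac{r^\lambda m[\Psi](r)}{\Psi(r)}
 \le\frac{2p^\lambda m[Z_t](p)}{Z_t(p)},
\]
which stays bounded as $t\to\infty$. Fatou's lemma gives $\int_0^1z^{\rho-1-\lambda}\,\rd z<\infty$,
i.e.\ $\rho>\lambda$.
\end{proof}

\subsection{The Scaling Attractor}

By Theorem~\ref{domains}, a solution whose datum violates (b) has no scaling limit. It may still have limits
along sequences of times. We finish by describing all such limits, which completes the answer to (Q3).
The next definition is the analogue of the proper scaling attractor in \cite{MP08}.

\begin{definition}\label{defA}
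The \emph{scaling attractor} $\cA$ is the set of all $U\in\cB$ for which there exist $\Psi_n\in\cB$ with
$M[\Psi_n]=1$ and numbers $t_n,s_n\to\infty$ such that $R_{t_n,s_n}S(t_n)\Psi_n\Rightarrow U$.
\end{definition}

\noindent
The dynamics on $\cA$ is given by the mappings $P_{T,s}:=R_{T,s}S(T-1)$, $T\ge1$, $s>0$, which evolve a state
from time $1$ to time $T$ and then rescale it. The constructions in the proofs of (ii) and (iii) below follow
\cite{MP08}; the one for (ii) goes back to Doeblin's universal laws in probability theory.

\begin{theorem}\label{attractor}
Let Assumption~\ref{ass} hold.
\begin{enumerate}
\item The mapping $S(1)$ is a homeomorphism from $\cB_\infty$ onto $\cA$, and
$P_{T,s}S(1)=S(1)R_{T,s}$. Thus $\cA$ consists of the values of the eternal solutions at time $1$, and the
dynamics on $\cA$ is conjugate to the linear rescaling of the data.
\item There exists a single solution $\Phi$, starting from a finite measure on $\NN$ with $M(0)=1$, such that
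for every $U\in\cA$ there are $t_n,s_n\to\infty$ with $R_{t_n,s_n}\Phi(t_n)\Rightarrow U$.
\item The points $U\in\cA$ that satisfy $P_{T,s}U=U$ for some $T,s>1$ are dense in $\cA$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first show that $\cA\subseteq S(1)\cB_\infty$. Let $U$, $\Psi_n$, $t_n$, $s_n$ be as in
Definition~\ref{defA}, and set $\widetilde\Psi_n:=R_{t_n,s_n}\Psi_n$. Then $M[\widetilde\Psi_n]=t_n$ and
$S(1)\widetilde\Psi_n\Rightarrow U$. By Theorem~\ref{main}\,(ii), $\widetilde\Psi_n$ converges to some
$\Psi\in\cB$ with $S(1)\Psi=U$. Let $t\in(0,1)$. Since $\Lambda(\tau,\cdot)\le C_0/\tau$ for every solution, we have
$S(t)\widetilde\Psi_n\le t^{-C_0}S(1)\widetilde\Psi_n$. The generalised dominated convergence theorem and
\eqref{Mbounds} now give
\[
 M[\Psi]\ge M[S(t)\Psi]=\lim_{n\to\infty}M[S(t)\widetilde\Psi_n]\ge\frac1t.
\]
As $t$ was arbitrary, $\Psi\in\cB_\infty$.

Next, choose transforms $\Psi_k$ of measures supported on finitely many positive rationals, in such a way that
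every element of $\cB$ is the limit of a subsequence. Put $t_0:=1$. Recursively, choose $t_k\ge t_{k-1}+1$
with $t_{k-1}M[\Psi_k]\le2^{-k}t_k$, and then an integer $s_k\ge k$ such that
$\Theta_k:=R_{t_k,s_k}^{-1}\Psi_k$ is the transform of a measure on $\NN$ and
$t_k\sum_{j<k}m[\Theta_j](1/s_k)\le2^{-k}$. Since $M[\Theta_j]\le2^{-j}/t_{j-1}$, the sum
$\Theta:=\sum_j\Theta_j$ is the transform of a finite measure on $\NN$ with $M[\Theta]\le1$, and
\[
 \dist(R_{t_k,s_k}\Theta,\Psi_k)\le t_k\sum_{j<k}m[\Theta_j](1/s_k)+t_k\sum_{j>k}M[\Theta_j]\le2^{1-k}.
\]
After dividing $\Theta$ by $M[\Theta]$ and multiplying all $t_k$ by the same number, we may assume that
$M[\Theta]=1$. Given $\Psi\in\cB_\infty$, we have $R_{t_k,s_k}\Theta\to\Psi$ along a subsequence. Along this
subsequence, $R_{t_k,s_k}S(t_k)\Theta\Rightarrow S(1)\Psi$ by \eqref{conj} and Theorem~\ref{main}\,(iii).
This proves that $\cA=S(1)\cB_\infty$ and that (ii) holds. The rest of (i) follows from
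Theorem~\ref{main}\,(ii) and \eqref{conj}.

For (iii), fix $\rho\in(\lambda,1)$ and let $\Psi$ be the transform of a finitely supported measure, so that
$m[\Psi](p)\le c\min\{1,p^{1-\lambda}\}$. For $s>1$ and $T:=s^{\rho-\lambda}$ set
$\Xi_s:=\sum_{k\in\mathbb Z}R_{T^k,s^k}\Psi$. Then
\[
 \dist(\Xi_s,\Psi)\le c\sum_{k=1}^\infty\bigl(s^{-k(1-\rho)}+s^{-k(\rho-\lambda)}\bigr)\to0
 \qquad\text{as } s\to\infty.
\]
Moreover, $R_{T,s}\Xi_s=\Xi_s$, which forces $M[\Xi_s]=\infty$. Hence data that are fixed by some $R_{T,s}$ with
$T,s>1$ are dense in $\cB_\infty$, and (iii) follows from (i).
\end{proof}

\begin{remark}
The form of the kernel is used in an essential way in \eqref{eq} and in Theorem~\ref{pos}. We make no claim
about other kernels of homogeneity $\lambda$, nor about rates of convergence in \eqref{conv}.
\hfill$\lozenge$
\end{remark}

\end{document}
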